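\documentclass{amsart}
\usepackage{mathtools,amssymb,esint,hyperref}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\CAP}{Cap}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
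\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{roadmap}{Roadmap}
\numberwithin{equation}{section}

\title[The strong geometric lemma in Carnot groups]{The critical exponent in the strong geometric lemma for Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, in every Carnot group, the critical exponent for Carleson integrability of the $\beta$--numbers of codimension--1 intrinsic Lipschitz graphs. It is the growth rate in an extremal problem about caps of convex bodies. We also prove an endpoint estimate, with exponent at most twice the step, and find the exact range of admissible $L_p$ averages. The critical exponent is $2s$ for free groups of step $s$, where it is attained, and $s$ for model filiform groups of step $s\ge4$, where it is not.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{Dor}, Dorronsoro characterized Sobolev functions by how well they are approximated by affine functions on balls. The geometric form of his result uses the $\beta$--numbers of Jones \cite{Jones}. For an $N$--dimensional set $\Gamma\subset\R^{N+1}$ and $1\le p<\infty$, let
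\begin{equation}\label{eq:beta}
\beta_{p,\Gamma}(x,r)=\inf_P\left[r^{-N}\int_{B(x,r)\cap\Gamma}\left(\frac{d(z,P)}{r}\right)^p\ud\cH^N(z)\right]^{1/p},
\end{equation}
where $P$ ranges over hyperplanes. For $p=\infty$, use the supremum.

\begin{thm}[Dorronsoro]
If $\Gamma\subset\R^{N+1}$ is a Lipschitz graph, $q=2$, and $\frac12<\frac1p+\frac1N$, then
\begin{equation}\label{eq:sgl}
\int_0^R\int_{B(z,R)\cap\Gamma}\beta_{p,\Gamma}(x,r)^q\ud\cH^N(x)\frac{\ud r}{r}\lesssim R^N\qquad\text{for every ball }B(z,R).
\end{equation}
\end{thm}

Inequality \eqref{eq:sgl} is called the strong geometric lemma with exponent $q$. It is a basic ingredient of David and Semmes's theory of uniform rectifiability \cite{DS}.

The same inequality makes sense in a Carnot group $G$ with Lie algebra $\fg=V_1\oplus\dots\oplus V_s$ and $\dim V_1\ge2$. There $N$ is the homogeneous dimension minus one, $P$ ranges over vertical planes (preimages of affine hyperplanes of $V_1$), and $\Gamma$ is a codimension--1 intrinsic Lipschitz graph in the sense of Franchi, Serapioni, and Serra Cassano \cite{FSS,FS}.

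Earlier work has focused on the Heisenberg groups $\H_n$. After the weak geometric lemma of \cite{CFO}, Chousionis, Li, and Young \cite{CLY1} proved \eqref{eq:sgl} with $p=q=2$ in $\H_n$ for $n\ge2$, by slicing the graph and applying the Dorronsoro theorem of F\"assler and Orponen \cite{FO}. Building on the work of Naor and Young \cite{NY}, they then showed that in $\H_1$ it fails for $q<4$ \cite{CLY2} and holds for $q=4$ \cite{CLY3}. Low-dimensional graphs in $\H_n$ are treated in \cite{CFZ}. In \cite{CLY3}, the authors raise the problem for other Carnot groups, and ask whether the optimal exponent can be any prescribed integer.

In this paper we identify the critical exponent of every Carnot group. Fix an inner product on $\fg$ that makes the layers orthogonal. A unit covector $\nu\in V_1^*$ determines the subalgebra
$$\fw_\nu=\ker\nu\oplus V_2\oplus\dots\oplus V_s.$$
For a compact convex set $\cC\subset V_1$, let
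$$\CAP(\cC,\nu)=\{V\in\cC:\nu(V)\ge\max\nolimits_\cC\nu-1\}.$$
A \emph{chord} of a set is a difference of two of its points. We call $\cC$ \emph{$r$--round} if, for every unit $\nu$, every $k$, and every unit vector $Z\in\fw_\nu\cap V_k$, the vector $r^kZ$ lies in the convex hull of the brackets $[U_1,[U_2,\dots,U_k]]$ of $k$ chords of $\CAP(\cC,\nu)$. Define
$$\Lambda_G(r)=\inf\{\diam\cC:\cC\text{ is $r$--round}\},\qquad q_G=\limsup_{r\to\infty}\frac{\log\Lambda_G(r)}{\log r}.$$
For instance, in $\R^2$ the caps must have width $r$, so $\Lambda_G(r)\approx r^2$. In $\H_1$ they must have area about $r^2$, so $\Lambda_G(r)\approx r^4$.

We also need an algebraic invariant. Let $m(\nu)$ be the least $m$ such that $\fw_\nu$ is generated by its elements of degree at most $m$, and let $m_G=\max_\nu m(\nu)$. Thus $m_G\le s$.

\begin{thm}\label{thm:main}
Let $G$ be a Carnot group of rank at least two, $1\le p\le\infty$, and $0<q<\infty$.
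\begin{enumerate}
\item Suppose that $\frac1q<\frac1p+\frac1N$, and that $q>q_G$ or $q\ge2m_G$. Then every intrinsic $\lambda$--Lipschitz graph in $G$ satisfies \eqref{eq:sgl}, with a constant depending only on $G,\lambda,p,q$.
\item If $q<q_G$ or $\frac1q\ge\frac1p+\frac1N$, then there is an intrinsic Lipschitz graph in $G$ for which the left side of \eqref{eq:sgl} is infinite on some ball.
\end{enumerate}
Moreover, $\max\{2,m_G\}\le q_G\le2m_G\le2s$.
\end{thm}

In many groups we obtain the exact set of admissible pairs $(p,q)$. Recall that the model filiform algebra of step $s$ has a basis $Y,Z_1,\dots,Z_s$ whose only nonzero brackets are $[Y,Z_k]=Z_{k+1}$, $k<s$.

\begin{cor}\label{cor:examples}
In each of the following cases, \eqref{eq:sgl} holds for all intrinsic Lipschitz graphs in $G$ if and only if $\frac1q<\frac1p+\frac1N$ and
\begin{enumerate}
\item $q\ge2$, when $m_G=1$;
\item $q\ge4$, when $m_G=2$, for example when $G$ is the group of unipotent upper triangular matrices of any size at least $3$;
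\item $q\ge2s$, when $G$ is free of step $s$;
\item $q>s$, when $G$ is the model filiform group of step $s\ge4$.
\end{enumerate}
The Engel group, which is model filiform of step $3$, has $q_G=4$.
\end{cor}

The groups in case (1) are the hypergenerated groups of \cite{LNPV}, and cases (1) and (2) include all groups of step two. In $\H_n$, $n\ge2$, the theorem of \cite{CLY1} thus extends to exactly the range $p<\frac{4n+2}{2n-1}$. In $\H_1$, the theorem of \cite{CLY3} holds even for $\beta_\infty$. Regarding the question in \cite{CLY3}, every positive even integer is the least admissible exponent of some group, and every integer $s\ge4$ is a critical exponent that is not admissible.

The proof does not use slices or characteristic curves. We study $\Gamma$ on boxes of length $L$ and height $\alpha L$, and show that the boxes on which it is not flat satisfy a packing condition with weight $\alpha^2$. Boxes of varying aspect ratio and weighted packing conditions go back to \cite{NY}. We orient our boxes by a sequence of approximations to the slope of $\Gamma$, produced by a form of mirror descent \cite{NeYu}. The convex function driving the descent is the logarithmic Laplace transform of a round body, which is self-concordant as in the work of Bubeck and Eldan \cite{BE}.

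The main obstacle in higher step is that a set with constant normal need not be a half-space; see \cite{AKL,BL}. We show that such a set is flat on boxes of length $\delta$ and height $1$, up to an error of order $\delta^{2+\omega}$ with $\omega>0$. This just beats the weight $\alpha^2=\delta^{-2}$. For the converse, we build a round body from the Bellman function of \eqref{eq:sgl}.

We do not decide the borderline case $q=q_G$ for all groups with $q_G<2m_G$. In particular, we do not know whether $q=4$ is admissible in the Engel group. Proposition~\ref{prop:body} gives a necessary condition.

\begin{roadmap}
Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:boxes} we construct the boxes and the approximate slopes, and in Section~\ref{sec:compare} we compare several kinds of $\beta$--numbers. Section~\ref{sec:sgl} proves part (1) of Theorem~\ref{thm:main}, assuming one proposition about sets with almost constant normal. Section~\ref{sec:sharp} proves the rest of the theorem and the corollary. The remaining proposition is proved in Section~\ref{sec:normal}.
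\end{roadmap}

\section{Preliminaries}\label{sec:prelim}

Let $d$ be the Carnot--Carath\'eodory metric and $\zero$ the identity. We write $\|g\|=d(\zero,g)$ and $B(r)=B(\zero,r)$; balls are open. Haar measure is denoted by $|\cdot|$ or $\mathrm{d}x$. Elements of $\fg$ act as left-invariant vector fields, and covectors in $V_1^*$ are also regarded as homomorphisms $G\to\R$. Implicit constants may depend on $G,\lambda,p,q$.

Let $X_1,\dots,X_n,Y$ be an orthonormal basis of $V_1$, with dual coordinates $\bx=(x_1,\dots,x_n)$ and $y$. For $\theta,\xi\in\R^n$, let
$$\ell_\theta=y-\theta\cdot\bx,\qquad\W_\theta=\{g\in G:\ell_\theta(g)=0\},\qquad D_\theta\xi=\xi\cdot X+(\theta\cdot\xi)Y,$$
and let $\fw_\theta$ be the Lie algebra of $\W_\theta$. The standard basis of $\R^n$ is $\be_1,\dots,\be_n$.

If $U\in V_1$ and $\nu(U)\ne0$, then
\begin{equation}\label{eq:generators}
\fw_\nu\text{ is generated by the spaces }\ad_U^{k-1}(\ker\nu),\quad1\le k\le m(\nu).
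\end{equation}
Indeed, the subalgebra generated by these spaces for all $k\ge1$ is normalized by $U$, so it equals $\fw_\nu$. Its elements of degree at most $m(\nu)$ involve only $k\le m(\nu)$.

For $0<\lambda<1$, a set $\Gamma$ is an \emph{intrinsic $\lambda$--Lipschitz graph} in the direction $Y$ if it meets every coset $ge^{\R Y}$ and $y|_\Gamma$ is $\lambda$--Lipschitz. The second condition is the cone condition of \cite{CLY1}. The first is harmless: if $\phi$ is a $\lambda$--Lipschitz extension of $y|_\Gamma$ to $G$, then $\{y=\phi\}$ contains $\Gamma$ and satisfies both.

Let $E=\Gamma e^{(0,\infty)Y}$ be the region above $\Gamma$. The cone $\{g:y(g)>\lambda\|g\|\}$ is preserved by left and right multiplication by $e^{tY}$, $t\ge0$. Consequently
\begin{equation}\label{eq:cone}
(E\cup\Gamma)g\subset E\qquad\text{whenever }y(g)>\lambda\|g\|.
\end{equation}
The region below $\Gamma$ has the symmetric property, and both regions are open.

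Define a measure $\mu$ on $\Gamma$ by
\begin{equation}\label{eq:mu}
\int_Gf\ud x=\int_\Gamma\int_\R f(ze^{tY})\ud t\ud\mu(z).
\end{equation}
For any $\theta$, projection along the cosets of $e^{\R Y}$ takes $\mu$ to Haar measure on $\W_\theta$. If $z\in\Gamma$, then \eqref{eq:mu} gives $r\mu(B(z,r))\le|B(2r)|$. For small $c$, the ball $B(ze^{-rY/4},cr)$ lies below $\Gamma$ and its right translate by $e^{rY/2}$ lies above, so $|B(cr)|\le r\mu(B(z,r))$. Thus $\mu$ is Ahlfors $N$--regular, and $\mu\approx\cH^N|_\Gamma$.

As distributions, $Y\one_E=\mu$. By \eqref{eq:cone}, $(Y+\xi\cdot X)\one_E\ge0$ when $|\xi|<1/a_0$, where $a_0=\lambda/\sqrt{1-\lambda^2}$. Hence there is a \emph{slope} $a\colon\Gamma\to\R^n$ with $|a|\le a_0$ such that
\begin{equation}\label{eq:slope}
(D_\theta\xi)\one_E=\xi\cdot(\theta-a)\,\mu.
\end{equation}

Let $\F$ be the free Carnot group of step $s$ on orthonormal generators, again called $X_1,\dots,X_n,Y$, and let $\F_0=\{y=0\}\subset\F$. In either group, $B_t$ denotes the ball of radius $t$ about the identity, in the metric of $\F$. The next lemma transfers estimates from these groups to their quotients.

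\begin{lemma}\label{lem:push}
Let $T$ be a homomorphism from $\F$ or $\F_0$ onto a simply connected nilpotent Lie group $H$, and let $v=|T(B_1)|$. For bounded, compactly supported $\psi$, define $T_*\psi$ by
$$\int_Hf\,T_*\psi=v\int f(Tg)\psi(g)\ud g.$$
Then, with constants independent of $T$ and $H$:
\begin{enumerate}
\item $|T(B_t)|\approx_tv$ for $t>0$, and $|T(B_t)|\lesssim t^Cv$ for $t\ge1$;
\item $\one_{T(B_{t/2})}\lesssim_tT_*\one_{B_t}\lesssim_t\one_{T(B_t)}$;
\item if $\psi$ is smooth, so is $T_*\psi$, and $T(Z)T_*\psi=T_*(Z\psi)$ for every left-invariant $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by covering a ball with left translates of a smaller ball. The function $v^{-1}T_*\psi$ is the integral of $\psi$ over the cosets of $\ker T$, which gives (3). Let $\phi_t=v^{-1}T_*\one_{B_t}$. Translating a coset by one of its points shows that $\phi_t\le\phi_{2t}(\zero)$ everywhere and that $\phi_t\ge\phi_{t/2}(\zero)$ on $T(B_{t/2})$. By covering, $\phi_{2t}(\zero)\lesssim\sup\phi_{t/4}\le\phi_{t/2}(\zero)$. Since $\int\phi_t=|B_t|$, part (2) follows.
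\end{proof}

\section{Boxes and slopes of intrinsic Lipschitz graphs}\label{sec:boxes}

Fix an intrinsic $\lambda$--Lipschitz graph $\Gamma$ and a compact convex set $\cC\subset V_1$ with nonempty interior. Let
$$M=1+\diam\cC,\qquad\cK=\{\theta\in\R^n:|\theta|<a_0+1\}.$$
No constant in Sections~\ref{sec:boxes}--\ref{sec:sgl} depends on $\cC$ or on the particular graph.

We first use $\cC$ to put a metric on the space of slopes. If $\Phi\colon\cK\to\R$ has positive definite Hessian $\sg_\theta$, write $|v|_\theta=|\sg_\theta^{1/2}v|$ and $|\xi|_\theta^*=|\sg_\theta^{-1/2}\xi|$, and let $\sd$ be the Riemannian distance of $\sg$.

\begin{lemma}\label{lem:potential}
There is a smooth convex $\Phi\colon\cK\to\R$ such that:
\begin{enumerate}
\item $\nabla\Phi\colon\cK\to\R^n$ is a diffeomorphism, $\sg_\theta\ge I$, $\|\sg_0\|\lesssim M^2$, and $|\nabla\Phi(\theta)|\lesssim M$ for $|\theta|\le a_0$;
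\item $|v|_{\theta'}\le e^{\sd(\theta,\theta')}|v|_\theta$ for all $v,\theta,\theta'$;
\item every chord $V$ of $\CAP(\cC,\ell_\theta/|\ell_\theta|)$ satisfies $|\bx(V)|_\theta^*+|\ell_\theta(V)|\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate so that $0\in\cC$, and let
$$\Phi_1(\theta)=\log\int_\cC e^{\ell_\theta(V)}\ud V,\qquad\Phi_2(\theta)=-\log\bigl((a_0+1)^2-|\theta|^2\bigr).$$
The first three derivatives of $\Phi_1$ are the mean, covariance, and third central moment of $-\bx(V)$, where $V$ has density proportional to $e^{\ell_\theta}\one_\cC$.

An upper semicontinuous log-concave probability density with mean zero and identity covariance has maximum at least $c$ and is bounded by $Ce^{-c|V|}$, with constants depending only on the dimension; see \cite[Section~5]{LV}. Apply this after an affine change of variables. It gives
$$|D^3\Phi_1(v,w,w)|\lesssim D^2\Phi_1(v,v)^{1/2}D^2\Phi_1(w,w).$$
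On the cap, the density is at least $e^{-|\ell_\theta|}$ times its maximum. So the cap lies within a bounded number of standard deviations of the mean, and its chords satisfy $|v\cdot\bx(V)|\lesssim D^2\Phi_1(v,v)^{1/2}$.

By direct computation, $\Phi_2$ satisfies the same third derivative bound, has Hessian $\gtrsim I$, and tends to infinity at $\partial\cK$. Take $\Phi=C(\Phi_1+\Phi_2)$ with $C$ large. Then $|D^3\Phi(v,w,w)|\le2|v|_\theta|w|_\theta^2$, which integrates to (2). Parts (1) and (3) follow from the properties just listed.
\end{proof}

From now on $\alpha$ ranges over $\{1,\frac12,\frac14,\dots\}$. For $\theta\in\cK$, define a norm on $V_1$ by
$$\|V\|_{\alpha,\theta}^2=(|\bx(V)|_\theta^*)^2+\alpha^{-2}\ell_\theta(V)^2,$$
and let $d_{\alpha,\theta}$ be its Carnot--Carath\'eodory metric. Let $T_{L,\alpha,\theta}\colon\F\to G$ be the homomorphism with
$$X_i\mapsto LD_\theta(\sg_\theta^{1/2}\be_i),\qquad Y\mapsto\alpha LY.$$
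The \emph{box} $xT_{L,\alpha,\theta}(B_t)$ is the $d_{\alpha,\theta}$--ball of radius $tL$ about $x$. By \eqref{eq:mu},
\begin{equation}\label{eq:mu box}
\mu(xT_{L,\alpha,\theta}(B_t))\le(t\alpha L)^{-1}|T_{L,\alpha,\theta}(B_{2t})|.
\end{equation}

If $\sd(\theta,\theta')\le\alpha$, then Lemma~\ref{lem:potential}(2) gives $|\theta-\theta'|_\theta\lesssim\sd(\theta,\theta')$ and
\begin{equation}\label{eq:norms}
\|V\|_{\alpha,\theta'}\le\bigl(1+C\alpha^{-1}\sd(\theta,\theta')\bigr)\|V\|_{\alpha,\theta}.
\end{equation}
Moreover, $T_{L,\alpha,\theta'}=T_{L,\alpha,\theta}\circ A$, where $A$ is an automorphism of $\F$ whose horizontal part is within $C\alpha^{-1}\sd(\theta,\theta')$ of an orthogonal map fixing $Y$. Let $K_t=e^YB_t\subset\F$. It follows that there is an $\eta_0>0$ such that, if $\sd(\theta,\theta')\le\eta_0\alpha$, then
\begin{equation}\label{eq:shear}
\tfrac12\le|\det A|\le2,\qquad K_{1/4}\subset A(K_{1/3})\subset K_{1/2},\qquad K_{1/8}\subset A(K_{1/6}).
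\end{equation}

We now construct approximate slopes $\vartheta_j$. The function $\sigma_j$ below marks the aspect ratios for which $\vartheta_j$ is nearly constant on its own boxes, and $\varphi_j$ records where $\vartheta_j$ has to be corrected. By \eqref{eq:slope}, the integral in \eqref{eq:stable} is a normalized average of $a-\vartheta_j(x)$ over a box.

\begin{prop}\label{prop:slopes}
Let $R\ge1$, $\epsilon>0$, $0<\eta<\frac14$, and let $\Psi\subset C_c^\infty(B_R)$ be finite. There are a power of two $L_0\approx1/M$ and continuous functions $\vartheta_j\colon G\to\cK$ and $\sigma_j,\varphi_j\colon G\to[0,1]$, $j\ge0$, with the following properties. Write
$$L_j=2^{-j}L_0,\quad r_j=2^{-j}e^{\eta j},\quad T^x_{j,\alpha}=T_{L_j,\alpha,\vartheta_j(x)},\quad Q_{j,\alpha}(x,t)=xT^x_{j,\alpha}(B_t).$$
\begin{enumerate}
\item[(a)] $\sigma_{j+1}=\max\{\frac34\sigma_j,\varphi_j\}$, $\sd(\vartheta_j,\vartheta_{j+1})\le\eta\sigma_{j+1}$, and $Q_{j,\alpha}(x,R)\subset B(x,r_j)$.
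\item[(b)] If $\sigma_j(x)\le\alpha$ and $z\in Q_{j,\alpha}(x,R)$, then
$$\sd(\vartheta_j(z),\vartheta_j(x))+|\sigma_j(z)-\sigma_j(x)|\le\eta\alpha.$$
\item[(c)] If $x\in B(6)$, $\sigma_j(x)\le\alpha$, and $\varphi_j(x)<\alpha/2$, then
\begin{equation}\label{eq:stable}
\left|\int_\F\one_E(xT^x_{j,\alpha}g)\,X_i\psi(g)\ud g\right|\le\epsilon\qquad\text{for all }\psi\in\Psi\text{ and all }i.
\end{equation}
\item[(d)] $\displaystyle\sum_jL_j^{-1}\int_G\varphi_j\ud x+\sum_j\int_{B(7)}\sigma_j^2\ud\mu\lesssim M$.
\end{enumerate}
The constants may depend on $R,\epsilon,\eta,\Psi$.
\end{prop}

\begin{proof}
We may assume that $\eta$ is small in terms of $R,\epsilon,\Psi$. Choose $\kappa$ small in terms of these and $\eta$, and then $c$ small in terms of $\kappa$. Constants called $C$ do not depend on $\eta,\kappa,c$.

Start with $\vartheta_0=0$ and $\sigma_0=1$. The first two statements of (a), for the steps before $j$, give $\|\sg_{\vartheta_j}\|^{1/2}\lesssim Me^{\eta j}$. The third statement follows if $L_0$ is a small multiple of $1/(RM)$.

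For $V\in V_1$, let $|V|_j=\sigma_j|\bx(V)|^*_{\vartheta_j}+|\ell_{\vartheta_j}(V)|$, a function on $G$. We maintain the bounds
\begin{equation}\label{eq:invariant}
|V\vartheta_j|_{\vartheta_j}\le\kappa L_j^{-1}|V|_j,\qquad|V\sigma_j|\le2\kappa L_j^{-1}|V|_j.
\end{equation}
All our functions are locally Lipschitz, and \eqref{eq:invariant} is understood at almost every time along every Lipschitz horizontal curve, with $V$ its velocity.

These bounds imply (b). Let $\theta=\vartheta_j(x)$ and follow a curve from $x$ of $d_{\alpha,\theta}$--length less than $RL_j$. As long as $\sd(\vartheta_j,\theta)\le\alpha$ and $\sigma_j\le2\alpha$, we have $|V|_j\le C\alpha\|V\|_{\alpha,\theta}$. The total change of $\vartheta_j$ and $\sigma_j$ is therefore at most $C\kappa R\alpha\le\eta\alpha$, and the two conditions persist.

\emph{The correction.} Suppose $\vartheta_j,\sigma_j$ are given, and write $L=L_j$. Call $(x,\alpha)$ \emph{unstable} if $x\in B(6)$, $\sigma_j(x)\le\alpha$, and \eqref{eq:stable} fails. Select a maximal disjoint family $\mathcal Q_j$ of the boxes $Q_{j,\alpha}(x,R)$ of unstable pairs, greedily in order of decreasing $\alpha$. These boxes lie in $B(7)$, and their volumes are bounded below because $\sigma_j\ge(3/4)^j$. So the family is finite.

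For $Q\in\mathcal Q_j$, let $x_Q,\alpha_Q,\theta_Q,T_Q,d_Q,\|\cdot\|_Q$ be the associated center, ratio, slope, homomorphism, metric, and norm, and let $v_Q=|T_Q(B_1)|$. Choose $\psi$ and $i$ violating \eqref{eq:stable}, and put $\psi_Q(z)=(T_Q)_*\psi(x_Q^{-1}z)$. By Lemma~\ref{lem:push}, $\psi_Q$ is supported in $Q$, $|\psi_Q|\le C$, and $|V\psi_Q|\le C\|V\|_Q/L$. By \eqref{eq:slope}, one of the vectors $\xi_Q=\pm\sg_{\theta_Q}^{1/2}\be_i$ satisfies
\begin{equation}\label{eq:correlation}
\int\psi_Q\,\xi_Q\cdot(a-\theta_Q)\ud\mu>\epsilon v_Q/L.
\end{equation}
Define $\vartheta_{j+1}$ and $\varphi_j$ by
\begin{gather*}
\nabla\Phi(\vartheta_{j+1})=\nabla\Phi(\vartheta_j)+c\sum_{Q\in\mathcal Q_j}\alpha_Q\psi_Q\xi_Q,\\
\varphi_j=\max_{Q\in\mathcal Q_j}\varphi_Q,\qquad\varphi_Q(z)=e^{-\kappa^2d_Q(x_Q,z)/L}\bigl(\alpha_Q-\sd(\vartheta_j(z),\theta_Q)\bigr)_+,
\end{gather*}
with $\varphi_j=0$ if $\mathcal Q_j$ is empty. Define $\sigma_{j+1}$ by (a).

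By (b), $\varphi_Q\ge\alpha_Q/2$ on $Q$. In the coordinate $\nabla\Phi$, the metric $\sg$ is given by the norms $|\cdot|^*$, and $|\xi_Q|^*_{\theta_Q}=1$. So Lemma~\ref{lem:potential}(2) gives $\sd(\vartheta_j,\vartheta_{j+1})\le Cc\alpha_Q\le2Cc\sigma_{j+1}$ on $Q$. This proves (a).

The box of any unstable $(x,\alpha)$ meets some $Q\in\mathcal Q_j$ with $\alpha_Q\ge\alpha$. Then $\sd(\vartheta_j(x),\theta_Q)\le2\eta\alpha_Q$ by (b), and $d_Q(x_Q,x)\le3RL$ by \eqref{eq:norms}. Hence $\varphi_Q(x)\ge\alpha_Q/2$, which proves (c).

\emph{The derivative bounds.} From $\sigma_j\le\frac43\sigma_{j+1}$ and $\sd(\vartheta_j,\vartheta_{j+1})\le Cc\sigma_{j+1}$, we get $|V|_j\le\frac32|V|_{j+1}$. By \eqref{eq:norms}, $\varphi_Q\|V\|_Q\le C|V|_{j+1}$ everywhere. Differentiating the definitions gives
\begin{align*}
|V\vartheta_{j+1}|_{\vartheta_{j+1}}&\le e^{Cc}\bigl(\tfrac32\kappa+Cc\bigr)L^{-1}|V|_{j+1}\le2\kappa L^{-1}|V|_{j+1},\\
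|V\varphi_Q|&\le\bigl(C\kappa^2+\tfrac32\kappa\bigr)L^{-1}|V|_{j+1}\le4\kappa L^{-1}|V|_{j+1}.
\end{align*}
Also $|V\sigma_j|\le3\kappa L^{-1}|V|_{j+1}$. Since $L_{j+1}=L/2$, this proves \eqref{eq:invariant} for $j+1$.

\emph{The energy.} Let
$$\mathcal E_j=\int_{B(7)}\bigl(\Phi(a)-\Phi(\vartheta_j)-\nabla\Phi(\vartheta_j)\cdot(a-\vartheta_j)\bigr)\ud\mu.$$
Then $\mathcal E_j\ge0$ and $\mathcal E_0\lesssim M$. On $Q$ we have $|\xi_Q\cdot(\vartheta_{j+1}-\theta_Q)|\le C\eta\alpha_Q$, and $\mu(Q)\le Cv_Q/(\alpha_QL)$ by \eqref{eq:mu box}. Convexity and \eqref{eq:correlation} give
$$\mathcal E_j-\mathcal E_{j+1}\ge\int\bigl(\nabla\Phi(\vartheta_{j+1})-\nabla\Phi(\vartheta_j)\bigr)\cdot(a-\vartheta_{j+1})\ud\mu\ge c(\epsilon-C\eta)\sum_{Q\in\mathcal Q_j}\frac{\alpha_Qv_Q}{L_j}.$$
Therefore $\sum_j\sum_Q\alpha_Qv_Q/L_j\lesssim M$. The exponential decay of $\varphi_Q$, together with Lemma~\ref{lem:push}(1) and \eqref{eq:mu box}, yields
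$$L_j^{-1}\int\varphi_Q\ud x+\int\varphi_Q^2\ud\mu\lesssim\alpha_Qv_Q/L_j.$$
Since $\sigma_{j+1}^2\le\frac9{16}\sigma_j^2+\varphi_j^2$, part (d) follows.
\end{proof}

\section{Comparing $\beta$--numbers}\label{sec:compare}

By an affine function on $G$ we mean an affine function of $\bx$. For $x\in\Gamma$, define the parametric numbers
$$\gamma_p(x,r)=r^{-1-N/p}\inf_{A\text{ affine}}\|y-A\|_{L_p(B(x,r),\mu)},$$
and write $[A]_{x,r}=|A(x)|+r|\nabla A|$.

\begin{lemma}\label{lem:affine}
There is a $c_0>0$ such that each affine $A$ satisfies $|A|\ge c_0[A]_{x,r}$ on a subset of $B(x,r)$ of $\mu$--measure at least $c_0r^N$. Moreover, $\beta_{p,\Gamma}\approx\gamma_p\lesssim1$.
\end{lemma}

\begin{proof}
If $|\xi|\le(1-\lambda)r/2$, the point $z\in\Gamma\cap xe^{\xi\cdot X}e^{\R Y}$ satisfies $d(x,z)\le|\xi|+\lambda d(x,z)$, so $d(x,z)\le r/2$. Choose $\xi$ so that $|A(z)|\gtrsim[A]_{x,r}$, and use Ahlfors regularity on a small ball about $z$.

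A vertical plane has the form $\{by=A\}$ with $b^2+|\nabla A|^2=1$, and the distance to it is $|by-A|$. This gives $\beta_{p,\Gamma}\lesssim\gamma_p\lesssim1$. For the converse, if $|b|\gtrsim1$ we divide by $b$. If $|b|$ is small, the first assertion applied to $A-by(x)$ shows that $|by-A|\gtrsim r$ on a set of measure $\gtrsim r^N$.
\end{proof}

\begin{lemma}\label{lem:exceptional}
Let $1\le q<\infty$ and $B=B(x,r)$ with $x\in\Gamma$. Suppose that for each $l\ge0$ there are a set $F_l$ and an affine $A_l$ with $|y-A_l|\lesssim2^{-l}r$ on $(\Gamma\cap B)\setminus F_l$. Then
$$\gamma_q(x,r)^q\lesssim r^{-N}\sum_{l\ge0}2^{-ql}\mu(F_l\cap B).$$
\end{lemma}

\begin{proof}
Suppose $k\ge1$ and $\mu(F_l\cap B)<c_0r^N/3$ for all $l<k$. Let $A=A_{k-1}$. By Lemma~\ref{lem:affine}, $[A-A_l]_{x,r}\lesssim2^{-l}r$ for $l<k$, and $[A-y(x)]_{x,r}\lesssim r$. Sorting points by the first $F_l$ that contains them, we get
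$$\gamma_q(x,r)^q\lesssim2^{-qk}+r^{-N}\sum_{l<k}2^{-ql}\mu(F_l\cap B).$$
This also holds for $k=0$. Take the first $k$ with $\mu(F_k\cap B)\ge c_0r^N/3$, or let $k\to\infty$ if there is none.
\end{proof}

The last lemma is the usual Sobolev-type improvement; compare \cite{Dor}.

\begin{lemma}\label{lem:sobolev}
Let $q\ge1$ and $\frac1q<\frac1p+\frac1N$. If $\Gamma$ satisfies \eqref{eq:sgl} for the pair $(q,q)$, then it does so for $(p,q)$.
\end{lemma}

\begin{proof}
For $p\le q$, use H\"older's inequality. Let $p>q$, and let $A_{z,t}$ attain $\gamma_q(z,t)$. By Lemma~\ref{lem:affine}, $[A_{z,t}-A_{z,t/2}]_{z,t/2}\lesssim t\gamma_q(z,t)$, and $A_{z,t}(z)\to y(z)$ as $t\to0$. So for $z\in\Gamma\cap B(x,r)$,
$$|y(z)-A_{x,2r}(z)|\lesssim r\gamma_q(x,2r)+\sum_{k\ge0}2^{-k}r\gamma_q(z,2^{-k}r).$$
We have $\gamma_q(z,t)\lesssim\gamma_q(z',2t)$ when $d(z,z')<t$. For $t\le r$, this implies
$$\|\gamma_q(\cdot,t)\|_{L_p(B(x,r),\mu)}\lesssim t^{N/p-N/q}\|\gamma_q(\cdot,2t)\|_{L_q(B(x,2r),\mu)}.$$
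Since $b=1+N/p-N/q$ is positive, Minkowski's and Jensen's inequalities give
$$\gamma_p(x,r)^q\lesssim\gamma_q(x,2r)^q+\sum_{k\ge0}2^{-kb}\fint_{B(x,2r)}\gamma_q(z,2^{1-k}r)^q\ud\mu(z).$$
Integrate in $x$ and $r$.
\end{proof}

\section{Strong geometric lemma in Carnot groups}\label{sec:sgl}

For a homomorphism $T\colon\F\to H$ and a measurable set $U\subset H$, define the \emph{defect}
$$\Delta_U(x;T,t)=\one_U(x)\,\bigl|\{g\in K_t:xT(g)\notin U\}\bigr|.$$
It measures how often an upward move from $x$ leaves $U$. Let $A_{L,h}$ be the automorphism of $\F$ with $X_i\mapsto LX_i$ and $Y\mapsto hY$. Call $U$ \emph{increasing} if $Ue^{tY}\subset U$ for $t\ge0$; then $Y\one_U$ is a positive measure. The following proposition is proved in Section~\ref{sec:normal}.

\begin{prop}\label{prop:local}
There are $\omega\in(0,1]$ and $C>0$ with the following property. For every sufficiently small $\delta>0$, there are $\epsilon>0$ and a finite set $\Psi\subset C_c^\infty(\F)$ such that, if $U\subset\F$ is increasing and $|\int_UX_i\psi|\le\epsilon$ for all $\psi\in\Psi$ and all $i$, then
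\begin{multline}\label{eq:local}
\int_{B_1}\Delta_U(\cdot\,;A_{\delta,1},\tfrac12)\le C\delta^{2+\omega}\min\left\{\int_{B_{20}}\Delta_U(\cdot\,;A_{1,1/2},\tfrac14),\ (Y\one_U)(B_{20})\right\}\\
+C\int_{B_{20}}\Delta_U(\cdot\,;A_{\delta^4,\delta^4},\tfrac14).
\end{multline}
\end{prop}

Let $\delta=2^{-J}$, where $J\ge9$ is a large constant fixed in the next proof. Let $\epsilon_1=\frac12(3/8)^J$, so that $2(3/4)^{4J}\le\epsilon_1$. Apply Proposition~\ref{prop:slopes} with the corresponding $\epsilon$ and $\Psi$, with $R\ge100$ large enough for $B_R$ to contain the supports, and with $\eta$ small in terms of $J$. Set
$$\Delta_{j,\alpha}(x)=\begin{cases}\Delta_E(x;T^x_{j,\alpha},\frac13)&\text{if }\sigma_j(x)\le\epsilon_1\alpha,\\0&\text{otherwise.}\end{cases}$$

\begin{lemma}\label{lem:packing}
We have $\displaystyle\sum_{j,\alpha}\frac{\alpha}{L_j}\int_{B(4)}\Delta_{j,\alpha}\ud x\lesssim M$.
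\end{lemma}

\begin{proof}
Constants called $C$ in this proof do not depend on $J$. Let $\chi\colon G\to[0,1]$ be $1$--Lipschitz, equal to $1$ on $B(4)$ and to $0$ outside $B(5)$. Put $b(j,\alpha)=\alpha L_j^{-1}\int\chi\Delta_{j,\alpha}$. The function $\Delta_{j,\alpha}$ is bounded and vanishes outside the $r_j$--neighborhood of $\Gamma$, so
\begin{equation}\label{eq:apriori}
\int_{B(7)}\Delta_{j,\alpha}\le Cr_j.
\end{equation}

Fix $j$ and $\alpha\le\delta$. Write $Q_t(x)=Q_{j,\alpha}(x,t)$ and $\varphi_j^*=\max_{j\le i<j+4J}\varphi_i$, and let
$$\Omega=B(6)\cap\{\sigma_j\le\alpha\},\quad P=\{\varphi_j^*\ge\epsilon_1\alpha\},\quad P'=B(7)\cap\{\sigma_j\ge\epsilon_1\alpha/4\}.$$
We claim that for $x\in\Omega$,
\begin{multline}\label{eq:one box}
\fint_{Q_{1/2}(x)}\Delta_{j+J,\alpha/\delta}\le C\fint_{Q_{20}(x)}\bigl(\delta^{2+\omega}\Delta_{j,\alpha/2}+\Delta_{j+4J,\alpha}+\one_P\bigr)\\
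+C\one_P(x)+C\alpha L_j\frac{\mu(P'\cap Q_{21}(x))}{|Q_1(x)|}.
\end{multline}
This is trivial if $x\in P$. Otherwise, let $T=T^x_{j,\alpha}$. By (c), Proposition~\ref{prop:local} applies to $U=\{g:xT(g)\in E\}$. The compositions of $T$ with the three automorphisms in \eqref{eq:local} are the maps $T^x_{i,\alpha'}$ with
$$(i,\alpha')=(j+J,\alpha/\delta),\qquad(j,\alpha/2),\qquad(j+4J,\alpha).$$
Lemma~\ref{lem:push} converts the integrals in \eqref{eq:local} into averages of $\Delta_E(z;T^x_{i,\alpha'},t)$ over the boxes in \eqref{eq:one box}.

If $z\in Q_{20}(x)$ and $\sigma_i(z)\le\epsilon_1\alpha'$, then (a) and (b) give
$$\sd(\vartheta_i(z),\vartheta_j(x))\le C(4/3)^{4J}\eta\alpha'\le\eta_0\alpha'.$$
So by \eqref{eq:shear},
$$\tfrac12\Delta_E(z;T^x_{i,\alpha'},\tfrac14)\le\Delta_{i,\alpha'}(z)\le2\Delta_E(z;T^x_{i,\alpha'},\tfrac12).$$
It remains to consider the points with $\sigma_i(z)>\epsilon_1\alpha'$. For the first pair $(i,\alpha')$, they contribute nothing to the left side. For the third pair, they lie in $P$, because
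$$\sigma_{j+4J}(z)\le\max\{2(3/4)^{4J}\alpha,\varphi_j^*(z)\}.$$
If there is such a point for the second pair, then $Q_{21}(x)\subset P'$ by (b). In that case we use the other entry of the minimum in \eqref{eq:local}. Testing against a smooth cutoff and using Lemma~\ref{lem:push} gives $(Y\one_U)(B_{20})\le C\alpha L_j\mu(Q_{21}(x))/|Q_1(x)|$. This proves \eqref{eq:one box}.

We integrate \eqref{eq:one box} over $\Omega$ against $\chi(x)\ud x$. Two consequences of (b) and \eqref{eq:norms} allow us to use Fubini's theorem. First, if $x\in\Omega$ and $z\in Q_{21}(x)$, then $x\in Q_{42}(z)$ and $|Q_1(x)|\approx|Q_1(z)|$. Second, if $\chi(z)\Delta_{j+J,\alpha/\delta}(z)>0$, then $\sigma_j(z)\le(4/3)^J\epsilon_1\alpha/\delta=\alpha/2$, so each $x\in Q_{1/4}(z)$ lies in $\Omega$ and satisfies $z\in Q_{1/2}(x)$. Using also $|\chi(x)-\chi(z)|\le r_j$ and \eqref{eq:apriori}, we obtain
$$\int\chi\Delta_{j+J,\alpha/\delta}\le C\delta^{2+\omega}\!\int\chi\Delta_{j,\alpha/2}+C\!\int\chi\Delta_{j+4J,\alpha}+C\bigl(|P|+\alpha L_j\mu(P')+r_j^2\bigr).$$
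After multiplication by $\delta^{-2}\alpha/L_j$, this reads
$$b(j+J,\alpha/\delta)\le C\delta^\omega b(j,\alpha/2)+C\delta^2b(j+4J,\alpha)+e(j,\alpha).$$
Summing geometric series in $\alpha$ and using (d), we find
$$\sum_{j,\alpha}e(j,\alpha)\lesssim_J\sum_j\left(L_j^{-1}\int\varphi_j^*\ud x+\int_{B(7)}\sigma_j^2\ud\mu+\frac{r_j^2}{L_j}\right)\lesssim_JM.$$

Fix $J$ so that $C\delta^\omega\le\frac14$, and let $S_k=\sum_{j\le k}\sum_\alpha b(j,\alpha)$. By \eqref{eq:apriori}, $S_k\lesssim M(k+1)e^{\eta k}$. Summing the recursion gives $S_k\le C_JM+\frac12S_{k+3J}$. Since $e^{3\eta J}<2$, iteration yields $S_k\le2C_JM$.
\end{proof}

Next we turn this bound into a statement about pairs of points of $\Gamma$.

\begin{lemma}\label{lem:two point}
There are a constant $\rho_1>0$ and sets $F(j,\alpha)\subset\Gamma\cap B(3)$ with
\begin{equation}\label{eq:packing}
\sum_{j,\alpha}\alpha^2\mu(F(j,\alpha))\lesssim M
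\end{equation}
and the following property. If $o,o'\in(\Gamma\cap B(3))\setminus F(j,\alpha)$ and $o'\in Q_{j,\alpha}(o,\rho_1)e^{tY}$, then $|t|\le3\alpha L_j$.
\end{lemma}

\begin{proof}
Fix $j,\alpha$, drop them from the notation for boxes and homomorphisms, and let $h=\alpha L_j$. Let $\cR$ be the set of pairs $(z,z')$ with
$$z\in E\cap B(4),\qquad\sigma_j(z)\le\epsilon_1\alpha,\qquad z'\in zT^z(K_{1/6})\setminus E.$$
Let $f$ be the sum of the two marginal densities of $\one_\cR(z,z')|Q(z,1)|^{-1}\ud z\ud z'$. By Lemma~\ref{lem:push}, $\int f\lesssim\int_{B(4)}\Delta_{j,\alpha}$.

Choose $0<\rho_0\le\frac18$ with $K_{\rho_0}^{-1}e^{2Y}B_{\rho_0}\subset K_{1/8}$. Suppose that $o\in B(3)$ and $\sigma_j(o)\le\epsilon_1\alpha/2$, and let $T=T^o$. By (b) and \eqref{eq:shear}, every $z\in Q(o,7)$ satisfies $\sigma_j(z)\le\epsilon_1\alpha$ and $T(K_{1/8})\subset T^z(K_{1/6})$. Consider points
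\begin{equation}\label{eq:pair}
x\in Q(o,5)\cap E,\qquad x'\in xT(e^{2Y}B_{\rho_0})\setminus E.
\end{equation}
For each $z\in xT(K_{\rho_0})$, we have $(x,z)\in\cR$ if $z\notin E$, and $(z,x')\in\cR$ if $z\in E$. Hence $f(x)+f(x')\ge2c$ for a constant $c>0$. So one of $x,x'$ lies in $\cN=\{f\ge c\}$.

Let $\rho_1$ be much smaller than $\rho_0$. Let $F(j,\alpha)$ consist of the $o\in\Gamma\cap B(3)$ such that $\sigma_j(o)>\epsilon_1\alpha/2$, or such that $oe^{\R Y}\cap\cN$ has length at least $\rho_1h/2$. By \eqref{eq:mu}, the points of the second kind have measure $\lesssim|\cN|/h$. Thus \eqref{eq:packing} follows from (d) and Lemma~\ref{lem:packing}.

Finally, suppose that $o\notin F(j,\alpha)$ and $o'=oT(g)e^{tY}$, with $g\in B_{\rho_1}$ and $|t|>3h$. For $0<u<\rho_1$, let
$$(x,x')=\begin{cases}\bigl(oe^{uhY},\ oT(g)e^{(2+u)hY}\bigr)&\text{if }t>3h,\\\bigl(oT(g)e^{-(2+u)hY},\ oe^{-uhY}\bigr)&\text{if }t<-3h.\end{cases}$$
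These pairs satisfy \eqref{eq:pair}, so for each $u$ one of the two points is in $\cN$. One point lies on $oe^{\R Y}$ and the other on $o'e^{\R Y}$. Therefore $o'\in F(j,\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We have $q\ge2$, since $q_G\ge2$ by the elementary Lemma~\ref{lem:lower} below. By Lemmas~\ref{lem:affine} and \ref{lem:sobolev}, and after translating and dilating, it suffices to bound $\int_0^1\int_{B(1)}\gamma_q^q\ud\mu\,\frac{\mathrm{d}r}{r}$.

Say that $(L,\alpha)$ \emph{covers the scale} $\rho$ if, for every $\theta\in\cK$ and every unit $Z\in\fw_\theta\cap V_k$, we have $\rho^kZ=T_{L,\alpha,\theta}(Z')$ for some $Z'$ of degree $k$ with $|Z'|\lesssim1$. In that case $\W_\theta\cap B(c\rho)\subset T_{L,\alpha,\theta}(B_{\rho_1})$. Any $g\in G$ can be written as $we^{\ell_\theta(g)Y}$ with $w\in\W_\theta$ and $\|w\|\lesssim\|g\|$. So Lemma~\ref{lem:two point} gives a power of two $C_1\approx1$ such that, if $(L_j,\alpha)$ covers the scale $C_12^{-i}$, then
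\begin{equation}\label{eq:slab}
|\ell_{\vartheta_j(o)}(o')-\ell_{\vartheta_j(o)}(o)|\le3\alpha L_j
\end{equation}
for all $o,o'\in(\Gamma\cap B(3))\setminus F(j,\alpha)$ with $d(o,o')\le2^{1-i}$.

For $i,l\ge0$, we will choose $\cC$, $\alpha$, and a power of two $L$ so that $(L,\alpha)$ covers the scale $C_12^{-i}$ and $\alpha L=C_12^{-i-l}$. If $L=L_j$ for some $j\ge0$, let $F_{i,l}=F(j,\alpha)$. Otherwise let $F_{i,l}=\Gamma\cap B(3)$. By \eqref{eq:slab}, Lemma~\ref{lem:exceptional} applies to the sets $F_{i,l}$ when $x\in\Gamma\cap B(1)$ and $2^{-i-1}<r\le2^{-i}$. Integrating,
\begin{equation}\label{eq:final}
\int_0^1\int_{B(1)}\gamma_q^q\ud\mu\frac{\ud r}{r}\lesssim\sum_{i,l\ge0}2^{-ql}\mu(F_{i,l}).
\end{equation}

\emph{The case $q>q_G$.} Let $\cC$ be $2^l$--round with $M\lesssim1+\Lambda_G(2^l)$. We may assume that it has interior, because a cap of a Minkowski sum contains a translate of the corresponding cap of each summand. Take $\alpha=1$ and $L=C_12^{-i-l}$. By Lemma~\ref{lem:potential}(3), $L$ times any chord of the cap in the direction $\ell_\theta$ is the image under $T_{L,1,\theta}$ of a bounded horizontal vector. So $(L,1)$ covers the scale $2^lL$, as required. We have $L>L_0$ for only $O(1+\log M)$ values of $i$. Hence \eqref{eq:packing} gives $\sum_i\mu(F_{i,l})\lesssim1+\Lambda_G(2^l)$, and \eqref{eq:final} is bounded.

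\emph{The case $q\ge2m$, where $m=m_G$.} Let $\cC$ be the unit ball for all $i$ and $l$. Take $\alpha=2^{-ml}$ and $L=C_12^{-i+(m-1)l}$, and let $\rho=\alpha^{1-1/m}L=C_12^{-i}$. Since $\sg_\theta\ge I$, the vectors $\alpha LY$ and $LD_\theta\xi$, $|\xi|\le1$, are images of horizontal vectors of norm at most one. For $k\le m$ we have $\rho^k\le\alpha^{k-1}L^k$, so $\rho^k\ad_Y^{k-1}D_\theta\xi$ is the image of a bounded vector of degree $k$. By \eqref{eq:generators} and the compactness of $\overline\cK$, taking brackets shows that $(L,\alpha)$ covers the scale $\rho$.

The map $(i,l)\mapsto(L,\alpha)$ is injective, and $2^{-ql}\le\alpha^2$. Also, $L>L_0$ only if $i\le ml+C$. So \eqref{eq:packing} bounds \eqref{eq:final} in this case too.
\end{proof}

\section{Sharpness and examples}\label{sec:sharp}

Part (2) of Theorem~\ref{thm:main} is a consequence of the following proposition.

\begin{prop}\label{prop:body}
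Suppose that the left side of \eqref{eq:sgl} is finite for every intrinsic $\frac12$--Lipschitz graph and every ball. Then $\frac1q<\frac1p+\frac1N$, and there are a compact convex set $\cC$ and $c>0$ such that $t^{-1}\cC$ is $ct^{-1/q}$--round for all $0<t\le1$. In particular, $q\ge q_G$.
\end{prop}

Fix a direction $Y$ and let $\cO=\{\nu\in V_1^*:|\nu-y|<\frac12\}$. A \emph{perturbation} of $\nu\in\cO$ is a function $u$ with $u-\nu\in C_c^\infty(G)$ whose horizontal differential $\nabla_Hu$ takes values in $\cO$. Then $u-y$ is $\frac12$--Lipschitz, so $\Gamma_u=\{u=0\}$ is an intrinsic $\frac12$--Lipschitz graph. Let $\mu_u$ be its measure. At points of $\Gamma_u$ where $Yu=1$, its slope $a$ satisfies $\nabla_Hu=\ell_a$.

\begin{lemma}\label{lem:bellman}
Under the hypothesis of Proposition~\ref{prop:body}, there is a bounded convex function $\Phi$ on $\{|\theta|<\frac12\}$ such that
\begin{equation}\label{eq:bellman}
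\int_0^\infty\int_{\Gamma_u}\gamma_p^q\ud\mu_u\frac{\ud r}{r}\le\int_{\Gamma_u}\bigl(\Phi(a)-\Phi(\theta)\bigr)\ud\mu_u
\end{equation}
for every perturbation $u$ of $\ell_\theta$ with $Yu=1$ on $\Gamma_u$.
\end{lemma}

\begin{proof}
Let $\cA(\nu)$ be the set of perturbations of $\nu$ with $u-\nu$ supported in $B(1)$. For $u\in\cA(\nu)$, the graphs $\Gamma_u$ and $\Gamma_\nu$ agree outside $B(1)$, so $\mu_u(B(1))=\mu_\nu(B(1))$. Define
$$I(u)=\iint_{\|x\|+r<1}\gamma_p(x,r)^q\ud\mu_u(x)\frac{\ud r}{r},\qquad\cB(\nu)=\sup_{u\in\cA(\nu)}\frac{I(u)}{\mu_\nu(B(1))}\in[0,\infty].$$

The integral $I$, and its part with $r>r_0$, are lower semicontinuous under locally uniform convergence of intrinsic $\frac12$--Lipschitz graphs. To see this, parametrize the graphs by $\W_0$. The optimal affine functions stay bounded by Lemma~\ref{lem:affine}. Passing to a limit of them shows that $\gamma_p$ is lower semicontinuous, and Fatou's lemma applies. If $u\in\cA(\nu)$, then $u+\nu'-\nu\in\cA(\nu')$ for $\nu'$ near $\nu$. So $\cB$ is lower semicontinuous as well.

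We claim that for $u\in\cA(\nu)$,
\begin{equation}\label{eq:dynamic}
\mu_\nu(B(1))\,\cB(\nu)\ge I(u)+\int_{B(1)}\cB(\nabla_Hu)\ud\mu_u.
\end{equation}
Let $\phi$ be bounded and continuous on $\cO$ with $\phi<\cB$. For $x\in\Gamma_u\cap B(1)$, write $\nu_x=\nabla_Hu(x)$, and choose $\nu_x+b_x\in\cA(\nu_x)$ with $I(\nu_x+b_x)>\phi(\nu_x)\mu_{\nu_x}(B(1))$. Add to $u$ the copy of $b_x$ that is dilated and translated to $B(x,t)$ and multiplied by $t$. For small $t$ the result lies in $\cA(\nu)$, and its rescaling from $B(x,t)$ to $B(1)$ converges to $\nu_x+b_x$ as $t\to0$. So for all small $t$, the pairs $(x',r)$ with $d(x,x')+r<t$ contribute at least $\int_{B(x,t)}\phi(\nabla_Hu)\ud\mu_u$ to $I$.

By Vitali's covering theorem, finitely many disjoint balls of this kind, with arbitrarily small radii, cover all but an arbitrarily small part of $\Gamma_u\cap B(1)$. Make these modifications simultaneously. As the radii tend to zero, the modified graphs converge to $\Gamma_u$, so in the limit we also keep the contribution to $I(u)$ of the scales $r>r_0$, for each $r_0>0$. Let $r_0\to0$ and let $\phi$ increase to $\cB$. This proves \eqref{eq:dynamic}.

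Suppose $|\theta\pm v|<\frac12$. Apply \eqref{eq:dynamic} to $u=\ell_\theta-t\chi\,\zeta(v\cdot\bx/t)$. Here $\chi\in C_c^\infty(B(1))$ takes values in $[0,1]$ and equals $1$ on a slightly smaller ball. The function $\zeta$ is smooth and periodic, $|\zeta'|\le1$, and $\zeta'$ takes each of the values $\pm1$ on nearly half of a period. Since $\nabla_Hu=\ell_{\theta+\chi\zeta'v}+O(t)$ and $\cB\ge0$, letting $t\to0$ and then improving $\chi$ and $\zeta$ gives
$$\cB(\ell_\theta)\ge\tfrac12\cB(\ell_{\theta+v})+\tfrac12\cB(\ell_{\theta-v}).$$

Next, $\cB(y)<\infty$. Otherwise we could take infinitely many disjoint balls in $B(1)$ centered on $\W_0$, and insert in each a rescaled perturbation of $y$ contributing at least $1$ to $I$. The result would be an intrinsic $\frac12$--Lipschitz graph that contradicts the hypothesis.

It follows that $0\le\cB(\ell_\theta)\le2\cB(y)$, so $\Phi(\theta)=-\cB(\ell_\theta)$ is bounded and convex. To get \eqref{eq:bellman}, apply \eqref{eq:dynamic} to the rescaling of $u$ from $B(R)$ to $B(1)$, and let $R\to\infty$.
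\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:body}]
Constants may now depend on $\Phi$. For $|\theta|\le\frac14$, write a supporting affine function of $\Phi$ at $\theta$ as $\theta'\mapsto\ell_{\theta'}(V_\theta)$. The vectors $V_\theta\in V_1$ are bounded, say by $R_0$. Let
$$\cC=\{V\in V_1:|V|\le R_0+1\text{ and }\ell_\theta(V)\le\Phi(\theta)\text{ for all }|\theta|\le\tfrac14\},$$
so that $\Phi(\theta)=\max_\cC\ell_\theta$ for $|\theta|\le\frac14$. It is enough to verify roundness in the directions $\ell_\theta$ with $|\theta|\le\frac18$. The Minkowski sum of the sets $\cC$ for finitely many choices of $Y$ then works in all directions.

Fix such a $\theta$ and $0<t\le1$. Let $P$ be $t^{-1}$ times the set of chords of $\{V\in\cC:\ell_\theta(V)\ge\Phi(\theta)-t\}$. This cap contains $V_\theta$, $V_\theta-tY$, and $V_\theta+\frac t2(\xi\cdot X-Y)$ for $|\xi|\le1$. So $Y\in P$, and $\bx(P)$ contains the unit ball. If $|v|\le\frac18$ and $|v\cdot\bx|\le1$ on $P$, then $\ell_{\theta+v}(V-V_\theta)\le t$ for all $V\in\cC$. This is clear on the cap. For $V$ outside the cap, the left side is nonpositive, as one sees at the point where the segment from $V_\theta$ to $V$ leaves the cap. Hence for such $v$,
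\begin{equation}\label{eq:cost}
\Phi(\theta+v)-\Phi(\theta)\le t-v\cdot\bx(V_\theta).
\end{equation}

Let $\xi_1,\dots,\xi_n$ be the semiaxes of the John ellipsoid of $\bx(P)$; then $D_\theta\xi_i\in2P$. Define $T\colon\F\to G$ by $X_i\mapsto D_\theta\xi_i$ and $Y\mapsto Y$. It maps $\F_0$ onto $\W_\theta$, and in the rest of the proof the balls $B_\rho$ are taken in $\F_0$. Let $r$ be the largest number such that, for every $k$ and every unit $Z\in\fw_\theta\cap V_k$, the vector $r^kZ$ is the image under $T$ of a vector of degree $k$ and norm at most one. Then $r\gtrsim1$, and $t^{-1}\cC$ satisfies the condition for $cr$--roundness in the direction $\ell_\theta$. We must show that $r^{-q}\lesssim t$.

We have $\W_\theta\cap B(cr)\subset T(B_{1/8})$. By the maximality of $r$, there are $k$ and a unit $Z\in\fw_\theta\cap V_k$ such that $|\langle Z,TZ'\rangle|\le r^k|Z'|$ on the Lie algebra of $\F_0$. So $g=\exp(Cr^kZ)$ lies outside $T(B_2)$ for a suitable $C$, and $\|g\|\lesssim r$.

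Let $\psi=T_*\psi_0\colon\W_\theta\to\R$, where $\psi_0\in C_c^\infty(B_1)$ is nonnegative and equal to $1$ on $B_{1/2}$. Let $\chi\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$. For a small constant $c_1$, define
$$u(we^{hY})=h-c_1\psi(w)\chi(h/r),\qquad w\in\W_\theta,\ h\in\R.$$
In these coordinates, $D_\theta\xi$ acts on the variable $w$ as $\Ad_{e^{hY}}D_\theta\xi=\sum_k\frac{h^k}{k!}\ad_Y^kD_\theta\xi$. By Lemma~\ref{lem:push} and the definition of $r$, the derivative of $\psi$ along a unit vector of degree $k$ is $O(r^{-k})$. So $|\nabla_Hu-\ell_\theta|\lesssim c_1/r$. Thus $u$ is a perturbation of $\ell_\theta$, its zero set is $\{h=c_1\psi(w)\}$, and on this set $Yu=1$ and $|a-\theta|\le\frac18$. Moreover, on $\Gamma_u$,
$$|(a-\theta)\cdot\xi_i|=c_1|T(\Ad_{e^{hY}}X_i)\psi|\lesssim c_1,$$
so \eqref{eq:cost} applies to $v=a-\theta$. The function $\one_{\{u>0\}}-\one_{\{\ell_\theta>0\}}$ has compact support, so \eqref{eq:slope} gives $\int(a-\theta)\ud\mu_u=0$. Therefore the right side of \eqref{eq:bellman} is $\lesssim t|T(B_1)|$, where the measure is taken in $\W_\theta$.

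To bound the left side, let $x\in\Gamma_u$ lie over $w\in T(B_{1/8})$. For $w'\in\W_\theta\cap B(w,cr)$, we have $\psi(w')\gtrsim1$ and $\psi(w'g)=\psi(w'g^{-1})=0$. The second difference of an affine function at these three points vanishes. Integrating in $w'$, we find
\begin{equation}\label{eq:bump}
\int_{B(x,Cr)}|y-A|\ud\mu_u\gtrsim r^N\qquad\text{for every affine }A.
\end{equation}
So $\gamma_p(x,r')\gtrsim1/r$ for $Cr\le r'\le2Cr$, and the left side of \eqref{eq:bellman} is $\gtrsim r^{-q}|T(B_1)|$. This proves $r^{-q}\lesssim t$.

Finally, fix one such $u$. By \eqref{eq:bump} and H\"older's inequality, $\gamma_p(z,R)\gtrsim_uR^{-1-N/p}$ for all large $R$ and all $z\in\Gamma_u\cap B(R/2)$. The left side of \eqref{eq:bellman} is finite, so $\int_1^\infty R^{N-q-qN/p}\frac{\mathrm{d}R}{R}<\infty$. That is, $\frac1q<\frac1p+\frac1N$.
\end{proof}

Parts (1) and (2) of Theorem~\ref{thm:main}, with $p=1$, imply $q_G\le2m_G$. The next lemma completes the proof of the theorem.

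\begin{lemma}\label{lem:lower}
We have $q_G\ge m_G$ and $q_G\ge2\min_\nu m(\nu)$. If $G'$ is a graded quotient of $G$ of rank at least two, with the quotient inner product, then $q_G\ge q_{G'}$.
\end{lemma}

\begin{proof}
Let $\cC$ be $r$--round and $k=m(\nu)$. Choose a unit $Z\in\fw_\nu\cap V_k$ orthogonal to $[\fw_\nu,\fw_\nu]$. Split each chord of $\CAP(\cC,\nu)$ into a part in $\ker\nu$ and a normal part, which has length at most one. A bracket with two entries from $\ker\nu$ lies in $[\fw_\nu,\fw_\nu]$. Pairing with $Z$ therefore gives $r^k\lesssim\diam\CAP(\cC,\nu)$, so $q_G\ge m_G$.

Translate so that $0\in\cC$, and let $\nu$ point toward a point of $\cC$ of maximal norm. The cap in this direction lies in a cap of height one of a ball of radius at most $\diam\cC$. Its diameter is thus $\lesssim1+\sqrt{\diam\cC}$, which gives the second bound.

For the last statement, the caps of the image of $\cC$ are images of caps of $\cC$, so the image is $r$--round.
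\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In cases (1)--(3), it suffices to show that $q_G\ge2m_G$. For $m_G=1$ this is Lemma~\ref{lem:lower}. If $m(\nu)=2$, some nonzero functional on $V_2$ vanishes on $[\ker\nu,\ker\nu]$. The alternating form it induces on $V_1$ has rank two, so $\H_1$ is a quotient of $G$. In $\H_1$ all $m(\nu)$ equal $2$, so $q_G\ge4$.

The unipotent algebra has horizontal generators $U_i$ with $\ad_{U_i}^2V_1=0$. Taking $U=U_i$ with $\nu(U_i)\ne0$ in \eqref{eq:generators} gives $m(\nu)\le2$. Equality holds when $\nu$ is dual to $U_1$.

In a free group, take $0\ne X\in\ker\nu$ and $U\notin\ker\nu$. Then $\ad_U^{s-1}X$ contains only one letter from $\ker\nu$, so it is not in $[\fw_\nu,\fw_\nu]$. Hence $m(\nu)=s$ for all $\nu$, and $q_G\ge2s$.

Now let $G$ be model filiform of step $s\ge3$, with $X_1=Z_1$. It has $\H_1$ as a quotient and $m(y)=s$, so $q_G\ge\max\{4,s\}$. For the reverse inequality, let $\cC$ be the Minkowski sum of a disc of radius $r^4$ and the ellipses with semiaxes $r^sX_1$ and $\rho r^sY$, for dyadic $\rho\in[r^{-s},2]$. Its diameter is $\lesssim r^4+r^s\log r$. We check that it is $cr$--round, using
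\begin{equation}\label{eq:filiform}
[U_1,[U_2,\dots,U_k]]=\pm y(U_1)\cdots y(U_{k-2})\det(U_{k-1},U_k)Z_k\qquad(k\ge2).
\end{equation}
Each cap of the disc has a tangential chord of length $\approx r^2$ and a normal chord of length $1$. This handles $k\le2$ in all directions. It also handles all $k$ unless $\nu$ is parallel to some $\ell_\theta$ with $|\theta|\le1$. In that case, take the ellipse with $|\theta|\le\rho\approx\max\{|\theta|,r^{-s}\}$. Mapping it to a disc shows that its cap has a chord $V=L(X_1+\theta Y)$ with $L\approx(r^s/\rho)^{1/2}$. If $|\theta|\le r^{-s}$, then $L\approx r^s$, and we bracket $V$ repeatedly with the normal chord. Otherwise $|y(V)|\gtrsim1$ and $L|y(V)|\approx r^s$, and we bracket the normal chord repeatedly with $V$. Either way we obtain $cr^sZ_k$ for $3\le k\le s$. So $q_G=\max\{4,s\}$.

It remains to exclude $q=s$. Suppose that $\cC$ is as in Proposition~\ref{prop:body} with $q=s$. Let $b$ be the minimum of $x_1$ on the face of $\cC$ where $y$ is maximal. Fix $\kappa>0$, put $t=\kappa\theta$, and let $\theta\to0^+$. On the set $\{V\in\cC:\ell_\theta(V)\ge\max_\cC\ell_\theta-2t\}$ we have $x_1\le b+2\kappa$. We also have $x_1\ge b-o(1)$ there, because limit points of these sets lie in the face. So for small $\theta$, the chords of the cap of $t^{-1}\cC$ in the direction $\ell_\theta$ satisfy $|x_1|\le3\kappa/t$ and $|y|\le5$. By \eqref{eq:filiform}, roundness forces $c^s/t\lesssim\kappa/t$. This is false for small $\kappa$.
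\end{proof}

\section{Sets with almost constant normal}\label{sec:normal}

In this section we prove Proposition~\ref{prop:local}. The proof is an induction, for which we enlarge the class of groups. A \emph{model group of depth $k$} is the quotient of the free Carnot group of step $s$ on $X_1,\dots,X_n,Y$, for some $n$, by all brackets of length at least two that contain $Y$ more than $k$ times. Free groups are model groups of depth $s$. In this section $\F$ denotes any model group; the notation $A_{L,h}$, $B_t$, $K_t$ still makes sense.

Let $H\subset\F$ be the subgroup generated by the $e^{\R X_i}$, and let $S$ be the semigroup generated by $H$ and $e^{tY}$, $t\ge0$. It is dilation invariant. It has nonempty interior by Krener's theorem, which states that the attainable sets of a bracket-generating family of vector fields have interior \cite[Theorem~8.1]{AS}. The description of sets with constant normal by the condition $OS\subset O$ is due to Bellettini and Le Donne \cite{BL}. In general, $e^Y$ is not an interior point of $S$. The following estimate is our substitute.

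\begin{lemma}\label{lem:constant}
For every model group there are $\omega\in(0,1]$ and $C>0$ such that every measurable $O\subset\F$ with $OS\subset O$ satisfies
$$|\{x\in O\cap B_1:xA_{t,1}(g)\notin O\}|\le Ct^{2+\omega}\qquad\text{for }g\in K_{1/2},\ 0<t\le1.$$
\end{lemma}

In depth $0$, the vector $Y$ is central, so $A_{t,1}(g)\in S$ and the lemma is trivial. We show that the lemma for a model group implies Proposition~\ref{prop:local} for the same group. We then show that the proposition in depth $k-1$ implies the lemma in depth $k$. This proves both statements in every depth.

\begin{proof}[Proof that Lemma~\ref{lem:constant} implies Proposition~\ref{prop:local}]
Fix a small $\delta$ and let $\tau=\delta^4$. Let $U_l$ be increasing sets such that $X_i\one_{U_l}\to0$ as distributions. We show that \eqref{eq:local} holds for infinitely many $l$, with $C$ independent of $\delta$ and of the sequence. The proposition then follows by contradiction, taking $\epsilon=1/l$ and letting $\Psi$ exhaust a countable dense set of test functions.

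After passing to a subsequence, $\one_{U_l}\to u$ weak-$*$ in $L_\infty$, with $X_iu=0$ and $Yu\ge0$. So for each $g\in S$, we have $u(xg)\ge u(x)$ for almost every $x$. Let $O^+$ be the largest open set on which $u>\frac12$ almost everywhere, and $O^-$ the largest on which $u\le\frac12$ almost everywhere. Then $O^+S\subset O^+$, and
\begin{equation}\label{eq:corkscrew}
x\notin O^-\implies x\operatorname{int}S\subset O^+,\qquad x\notin O^+\implies x(\operatorname{int}S)^{-1}\subset O^-.
\end{equation}
Indeed, if $W,W'$ are open and $W^{-1}W'\subset S$, then by Fubini's theorem one of $W\cap\{u>\frac12\}$ and $W'\cap\{u\le\frac12\}$ is null.

Let $\Sigma$ be the set of points of $B_5$ within distance $2\tau$ of $\F\setminus(O^+\cup O^-)$. Choose $g$ with $\|g\|\lesssim\tau$ such that $B_{3\tau}g$ and $gB_{3\tau}$ lie in $\operatorname{int}S$. The function $\one_{O^+}(zg)-\one_{O^+}(zg^{-1})$ is nonnegative, and by \eqref{eq:corkscrew} it equals $1$ on $\Sigma$. Integrating it over $B_5$ gives
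$$|\Sigma|\le|B_5g\mathbin\triangle B_5g^{-1}|\lesssim\tau.$$

Let $\cN_l$ be the set of $z\in B_5\setminus\Sigma$ that lie in $O^-\cap U_l$ or in $O^+\setminus U_l$. For $z\in B_5\setminus\Sigma$, the ball $B(z,2\tau)$ lies entirely in $O^+$ or entirely in $O^-$. The averages of $\one_{U_l}$ over $zA_{\tau,\tau}(K_{1/4})^{\pm1}$ converge to those of $u$, uniformly in $z\in B_5$. So for large $l$, they are at least $\frac13$ if $z\in O^+$ and at most $\frac23$ if $z\in O^-$. By Fubini's theorem,
\begin{equation}\label{eq:mixing}
|\cN_l|\lesssim\int_{B_{20}}\Delta_{U_l}(\cdot\,;A_{\tau,\tau},\tfrac14).
\end{equation}

Let $D_l$ be the left side of \eqref{eq:local} for $U_l$. It is the measure of the pairs $(x,g)\in B_1\times K_{1/2}$ with $x\in U_l$ and $xA_{\delta,1}(g)\notin U_l$. For such a pair, either one of these two points lies in $\Sigma\cup\cN_l$, or $x\in O^+$ and $xA_{\delta,1}(g)\in O^-$. Lemma~\ref{lem:constant} gives
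\begin{equation}\label{eq:crude}
D_l\lesssim\delta^{2+\omega}+|\cN_l|.
\end{equation}
It remains to show that, along a subsequence, either $D_l\lesssim|\cN_l|$ or both entries of the minimum in \eqref{eq:local} are $\gtrsim1$.

If no pair $(x,g)\in B_1\times K_{1/2}$ has $x\in O^+\cup\Sigma$ and $xA_{\delta,1}(g)\in O^-\cup\Sigma$, then $D_l\lesssim|\cN_l|$. So suppose there is such a pair. Within $2\tau$ of its two points, there are points $x'\notin O^-$ and $x''\notin O^+$. Replace $x''$ by $x''e^{-(y(g)-1/2)Y}$, which is still outside $O^+$. As $\delta\to0$, we have $A_{\delta,1}(g)\to e^{y(g)Y}$ uniformly on $K_{1/2}$. So $(x')^{-1}x''$ is as close to $e^{Y/2}$ as we like.

Fix a small ball $W$ near the identity whose closure lies in $\operatorname{int}S$, and let $W^+=x'W$ and $W^-=x''W^{-1}$. For small $\delta$, \eqref{eq:corkscrew} gives
$$W^\pm\subset(O^\pm\cap B_5)\setminus\Sigma,\qquad(W^+)^{-1}W^-\subset A_{1,1/2}(K_{1/4}).$$
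If $|\cN_l|\ge|W|/4$, then $D_l\lesssim1\lesssim|\cN_l|$. So we may assume that, for all large $l$, the set $U_l$ contains at least three quarters of $W^+$ and at most one quarter of $W^-$. Then the first entry of the minimum is $\gtrsim|W|^2$. Also, the averages of $u$ over $W^+$ and $W^-$ differ by at least $\frac12$. The Poincar\'e inequality \cite{Jer} bounds $\inf_c\int_{B_5}|u-c|$ by a constant times $|\nabla_Hu|(B_{20})$, so $(Yu)(B_{20})\gtrsim1$. By lower semicontinuity, $(Y\one_{U_l})(B_{20})\gtrsim1$ for large $l$. Now \eqref{eq:local} follows from \eqref{eq:mixing} and \eqref{eq:crude}.
\end{proof}

For the inductive step, we regard the brackets of $Y$ with the $X_i$ as new horizontal directions. We use an observation of Ambrosio, Kleiner, and Le Donne \cite{AKL}: a set with constant normal is monotone along every $\Ad_wY$, $w\in H$. The iteration that follows is in the spirit of Caffarelli and Peral \cite{CP}.

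\begin{proof}[Proof of Lemma~\ref{lem:constant} in depth $k$, given Proposition~\ref{prop:local} in depth $k-1$]
For a word $I=(i_1,\dots,i_l)$ of length $1\le|I|\le s$, let
$$X_I=X_{i_1}\cdots X_{i_l},\qquad Y_I=\ad_{X_{i_1}}\cdots\ad_{X_{i_l}}Y.$$
Let $\F'$ be the model group of depth $k-1$ with generators $X'_I$ and $Y$, and let $\omega'$ be its exponent in Proposition~\ref{prop:local}. Fix $0<t\le1$. For $0<L,h\le1$, define $T_{L,h}\colon\F'\to\F$ by
$$X'_I\mapsto Lt^{|I|-1}Y_I,\qquad Y\mapsto hY.$$
This is well defined because each $Y_I$ contains a copy of $Y$. No constant below depends on $t$ or $O$.

\emph{Slopes in the new directions.} Let $\rho(x)=e^{-\|x\|}$, and let $f(x)=\int\phi(g)\one_O(gx)\ud g$, where $\phi$ is a smooth, compactly supported probability density. Then $f$ is smooth, $X_if=0$, $Yf\ge0$, and $\int\rho\,Yf\lesssim1$ by integration by parts. For fixed $x$, the function
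$$P(w)=Yf(xw)=(\Ad_wY)f(x),\qquad w\in H,$$
is a nonnegative polynomial of bounded degree, and $X_IP(w)=Y_If(xw)$. Let $\bar P$ be its average over the unit ball $B_H$ of $H$ in exponential coordinates.

The sublevel set estimate for polynomials \cite{CW} gives $|\{w\in B_H:P(w)<b\bar P\}|\lesssim b^\omega$ for all $b>0$, where $\omega>0$ depends only on the degree. We decrease $\omega$ so that $\omega<\omega'$. On bounded sets, $P$ and all $X_IP$ are $O(\bar P)$. Since $P\ge0$, Taylor's formula along the flow of $X_i$ also gives $|X_iP|^2\lesssim\bar PP$ on $B_H$.

Let $\kappa>0$. Where $|X_iP|>\kappa P$, we therefore have $P\lesssim\kappa^{-2}\bar P$ and $|X_iP|\lesssim\kappa^{-1}\bar P$. For $|I|\ge2$, where $t^{|I|-1}|X_IP|>\kappa P$, we have $P\lesssim t\kappa^{-1}\bar P$ and $t^{|I|-1}|X_IP|\lesssim t\bar P$. Integrating over $B_H$ and then against $\rho(x)\ud x$, we obtain
\begin{equation}\label{eq:tails}
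\int\rho|Y_If|\lesssim1,\qquad\int\rho\bigl(t^{|I|-1}|Y_If|-\kappa Yf\bigr)_+\lesssim\kappa^{-1-\omega}+t^{1+\omega}\kappa^{-\omega}.
\end{equation}

\emph{A recursion.} Let
\begin{gather*}
\mathsf n(g)=\int_O\rho(x)\bigl(1-\one_O(xg)\bigr)\ud x,\qquad D(L,h)=\int_{K_{1/2}}\mathsf n(T_{L,h}g)\ud g,\\
\Theta(L,h)=L\bigl((L/h)^{1+\omega}+t^{1+\omega}\bigr),
\end{gather*}
where $K_{1/2}$ is taken in $\F'$. Integrating along horizontal paths, using \eqref{eq:tails}, and letting $f\to\one_O$, we get $D(L,h)\lesssim L+h$.

Let $\delta$ be small, let $\epsilon$ and $\Psi$ be given by Proposition~\ref{prop:local} for $\F'$, and suppose $L\le h$. For $\psi\in\Psi$,
\begin{multline*}
\left|\int f(xT_{L,h}g)\,X'_I\psi(g)\ud g\right|\le L\kappa\int|\psi(g)|\,Yf(xT_{L,h}g)\ud g\\
+L\int|\psi(g)|\bigl(t^{|I|-1}|Y_If|-\kappa Yf\bigr)_+(xT_{L,h}g)\ud g.
\end{multline*}
The first term is at most $C_\delta L\kappa/h$, by integration by parts. Choose $\kappa\approx_\delta h/L$ so that it is at most $\epsilon/2$. By \eqref{eq:tails}, the integral of the second term against $\rho(x)\ud x$ is $\lesssim_\delta\Theta(L,h)$. Now let $f\to\one_O$. It follows that the increasing set $\{g:xT_{L,h}(g)\in O\}$ satisfies the hypothesis of Proposition~\ref{prop:local}, except for a set of $x$ of $\rho\ud x$--measure $\lesssim_\delta\Theta(L,h)$. Integrating \eqref{eq:local} against $\rho(x)\ud x$ gives
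\begin{equation}\label{eq:recursion}
D(\delta L,h)\le C\delta^{2+\omega'}D(L,h/2)+CD(\delta^4L,\delta^4h)+C_\delta\Theta(L,h),
\end{equation}
with $C$ independent of $\delta$.

We have $\Theta(L,h)\le\delta^{-2-\omega}\Theta(\delta L,h)$ and $\omega<\omega'\le1$. So we can fix $\delta$ such that
$$C\delta^{2+\omega'}\Theta(L,h/2)+C\Theta(\delta^4L,\delta^4h)\le\tfrac12\Theta(\delta L,h).$$
When $L\ge\delta h$, the bound $D\lesssim L+h$ gives $D(L,h)\lesssim\Theta(L,h)$. In \eqref{eq:recursion}, the ratio of the two arguments of $D$ is at least $1/\delta$ times larger on the right than on the left. By induction on this ratio,
\begin{equation}\label{eq:decay}
D(L,h)\lesssim\Theta(L,h)\qquad\text{for all }0<L,h\le1.
\end{equation}

\emph{Conclusion.} The vectors $Y$ and $Y_I$ generate an ideal complementary to the Lie algebra of $H$. Also $T_{t,1}(X'_I)=A_{t,1}(Y_I)$. So for $g\in K_{1/2}\subset\F$, we have $A_{t,1}(g)\in T_{t,1}(g')H$, where $g'$ lies in a fixed compact subset of $\F'$ and $y(g')=y(g)$. Since $OH=O$,
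$$\mathsf n(A_{t,1}g)=\mathsf n(T_{t,1}g')=\mathsf n(T_{Rt,h}g''),\qquad h=y(g)/2,\quad g''=A_{1/R,1/h}(g').$$
Here $\frac14\le h\le\frac34$, and $R$ is a large constant, so $g''$ is close to $e^{2Y}$. We may assume $Rt\le1$. For a small $c>0$ and all $w\in K_c\subset\F'$, both $w$ and $w^{-1}g''$ lie in $K_{1/2}$, and
$$\mathsf n(T_{Rt,h}g'')\lesssim\mathsf n(T_{Rt,h}w)+\mathsf n\bigl(T_{Rt,h}(w^{-1}g'')\bigr).$$
Averaging over $w$ and using \eqref{eq:decay}, we get $\mathsf n(A_{t,1}g)\lesssim D(Rt,h)\lesssim t^{2+\omega}$. Since $\rho\approx1$ on $B_1$, the lemma follows.
\end{proof}

\end{document}
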